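# Fully Dynamic Steiner Forest: Tight Bounds on the Price of Low Recourse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Terminal pairs arrive and depart in a metric space. We must maintain a cheap network connecting every active pair while changing few edges. For Steiner *tree*, a constant competitive ratio is possible with constant amortized recourse. Gupta and Kumar (2014) and Long, Mahabadi, Sarkar and Tarnawski (2026) asked for a low-recourse analogue for Steiner *forest*. We show that none exists: even on the line, a constant ratio requires recourse $n^{\Omega(1)}$. With polylogarithmic recourse, the optimal deterministic ratio is $\Theta((\log\log n)^2)$. The upper bound adapts the dirt counters and partial resets that Solomon and Uzrad used for dynamic greedy set cover.

## 1. Introduction

### Model

A *demand* is a pair of distinct points in a metric space with distance $d$. Initially there are no demands, and each update inserts or deletes one. Every insertion creates a new demand, even if the same pair appeared before.

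After each update, the algorithm outputs a finite set of edges (pairs of points) that connects every active demand. Its cost is its total length, and OPT is the infimum cost of such a set. The algorithm is *$C$-competitive* if its cost is always at most $C\cdot\mathrm{OPT}$. It has *recourse $R$* if, for every $T$, the first $T$ updates cause at most $RT$ edge insertions and deletions. For randomized algorithms, both bounds need only hold in expectation on each fixed update sequence. Logarithms are base 2.

### Previous results

Imase and Waxman [IW91] introduced the dynamic Steiner tree problem. Gupta and Kumar [GK14] gave a fully dynamic $O(1)$-competitive algorithm for it with recourse $O(1)$. They posed the Steiner forest analogue as an open problem.

For Steiner forest with *insertions only*, Berman and Coulston [BC97] achieved ratio $O(\log n)$ without removing edges. The best result with recourse is due to Long, Mahabadi, Sarkar and Tarnawski [LMST26]: ratio $O(1)$ with recourse $O(\log n)$, again for insertions only. Their Question 5.3 asks whether one can handle the fully dynamic setting. For that setting we know of no earlier $o(\log n)$ ratio with polylogarithmic recourse, and no earlier superconstant lower bound.

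### New results

For $n,R\ge2$, let
$$\lambda=\log\left(2+\frac{\log n}{\log R}\right).$$

**Theorem 1.** Consider an algorithm on the real line that has recourse $R$ on all sequences with at most $n$ insertions. Its competitive ratio on these sequences is $\Omega(\lambda^2)$ if it is deterministic, and $\Omega(\lambda)$ if it is randomized. This holds with unlimited computation and arbitrary Steiner points.

**Theorem 2.** Fix $\varepsilon\in(0,1]$ and let $R\ge\log^{1+\varepsilon}n$. In any metric space, if at most $n$ demands are active at a time, there is a deterministic polynomial-time algorithm with recourse $O(R)$ and competitive ratio $O(\lambda^2)$. It uses only terminals that have already appeared. The hidden constants depend only on $\varepsilon$.

Thus every constant-competitive algorithm, even a randomized one, needs recourse $n^{\Omega(1)}$. This answers the fully dynamic question negatively. For every fixed $c>1$, the optimal deterministic ratio with recourse $O(\log^c n)$ is $\Theta((\log\log n)^2)$. The deterministic bounds also match for all larger recourse.

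### Approach

Solomon and Uzrad [SU23], building on Abboud et al. [AAGPS19], arrange a greedy set cover into geometric levels and allow it to become stale. They measure staleness by level-weighted *dirt* and bound only the total dirt. A partial reset at a *critical* level is paid for by the dirt it removes. We apply this scheme to the greedy ("gluttonous") Steiner forest algorithm of Gupta and Kumar [GK15].

There is an additional obstacle, pointed out in [LMST26]: one greedy step may buy a path with very many edges. We replace such paths by a few edges, using sparse summaries of the lower levels. The summaries cost a factor $O((\log\log n)^2)$, and Theorem 1 shows that deterministic algorithms cannot avoid this loss.

Sections 2 and 3 prove Theorem 2. Sections 4 and 5 prove Theorem 1.

## 2. Two static lemmas

For a pseudometric $\rho$ and a finite edge set $E$, write $\rho(E)$ for the total length of $E$. Write $\rho/E$ for the shortest-path pseudometric obtained by giving the edges of $E$ length zero. A shortest path in $\rho/E$ can be taken to be simple, with all interior vertices in $V(E)$.

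The first lemma is a version of the gluttonous analysis in [GK15]. A *class* of a pseudometric is a maximal set of points at mutual distance zero. Given a set of demands, a class is *open* if it contains exactly one endpoint of some demand.

**Lemma 3.** Let $F^*$ connect a finite set of demands, and let $\rho^0\ge\rho^1\ge\cdots$ be finitely many pseudometrics. Suppose $\rho^j$ has $k_j$ open classes, pairwise more than $2^j$ apart. Then $\sum_j k_j2^j=O(\rho^0(F^*))$.

*Proof.* Each open class is open for the demands of some component of $F^*$. We may therefore assume that $F^*$ is connected and restrict the space to its vertices.

Let $t_j$ be the minimum cost of a Steiner tree on the open classes in the quotient metric of $\rho^j$. Every open class contains an open class of each earlier pseudometric, so $k_j$ and $t_j$ are nonincreasing. Also $t_0\le\rho^0(F^*)$. Since $k_j\ne1$, doubling the tree into a tour gives $k_j2^j\le2t_j$.

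We claim that
$$j<j'\ \text{ and }\ k_{j'}\le k_j/2\quad\Longrightarrow\quad t_j-t_{j'}\ge k_j2^j/128. \tag{1}$$
Put $k=k_j$. A class of $\rho^{j'}$ that contains exactly one of the $k$ open classes of $\rho^j$ is still open. Hence these $k$ classes fall into at most $3k/4$ classes of $\rho^{j'}$.

Take an optimal tree for $t_j$ whose non-open vertices all have degree at least three. There are at most $k$ such vertices. Call an edge *short* if its length is at most $2^j/16$, and call the components formed by the short edges *blobs*.

If an open vertex shares its blob with another open vertex, then eight non-open vertices lie within distance $2^{j-1}$ of it. These sets of eight are disjoint for different open vertices. So at most $k/8$ open vertices share a blob, and at least $7k/8$ blobs contain an open vertex. Passing to $\rho^{j'}$ merges those blobs into at most $3k/4$ groups. We can then delete at least $k/8$ edges that are not short and remain connected. This proves (1).

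Group the indices with $k_j>0$ by $\lfloor\log k_j\rfloor$, and let $j_1<j_2<\cdots$ be the last indices of the groups. The group ending at $j_a$ contributes at most $4k_{j_a}2^{j_a}$ to the sum. For all but the last two groups, (1) bounds this by $512(t_{j_a}-t_{j_{a+2}})$, which telescopes. Each of the last two groups contributes at most $8t_0$. ∎

The second lemma simulates any path in a contracted metric by two edges. It uses the moat growing of Goemans and Williamson [GW95], in the prize-collecting clustering form of Bateni, Hajiaghayi and Marx [BHM11].

**Lemma 4.** Given a pseudometric $\rho$, a finite edge set $E$, $K\ge1$ and $\eta>0$, one can efficiently construct a forest $H$ on $V(E)$ such that:

1. $\rho(H)\le10K\rho(E)$ and $|H|\le10K\rho(E)/\eta$.
2. Any two points $u,v$, not necessarily in $V(E)$, can be connected by adding to $H$ at most two edges, of total $\rho$-length at most $(1+1/K)(\rho/E)(u,v)+2\eta$.

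*Proof.* **Growing moats.** Give each $x\in V(E)$ the budget $\phi(x)=K\sum_{e\in E:\,x\in e}\rho(e)$. Start with singleton clusters. Each current cluster $S$ with budget left increases a variable $y_S$ at unit rate, paying from the budgets of its vertices. A cluster that has no budget left at some moment of its existence is called *dead*.

Whenever two vertices $x,x'$ in different clusters satisfy
$$\sum_{S\text{ separating }x,x'}y_S=(\rho/E)(x,x'),$$
add $xx'$ to a forest $T_0$ and merge their clusters. Stop when all budgets are spent. Then $\sum_Sy_S=2K\rho(E)$, and for every pair the left side above is at most the right side.

Let $T$ be the union of the $T_0$-paths between pairs that no dead cluster separates. These paths exist because all final clusters are dead. Each path crosses the boundary of a dead cluster an even number of times, so no dead cluster has exactly one edge of $T$ leaving it.

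At any moment, contracting the current clusters turns $T$ into a forest with no dead leaf. The growing clusters therefore have average degree at most two in it. Integrating over time gives $(\rho/E)(T)\le2\sum_Sy_S=4K\rho(E)$. Replace each edge of $T$ by a shortest path in $\rho/E$, and add $E$. The resulting graph $T'$ has $\rho(T')\le5K\rho(E)$.

**Sparsifying.** Arrange the vertices of each component of $T'$ along a path of at most twice the component's cost. Make the first vertex a *portal*. Then make a vertex a portal whenever its distance along the path from the previous portal exceeds $\eta$. Let $H$ join consecutive portals. Property 1 follows, and every vertex is within $\eta$ of a portal of its component.

**Routing.** Let $u=x_0,\dots,x_m=v$ be a simple shortest path in $\rho/E$ with interior vertices in $V(E)$. Let $\ell(i,j)$ be the $\rho$-length of its edges outside $E$ between $x_i$ and $x_j$. Call $(i,j)$ *cheap* if $\rho(x_i,x_j)\le(1+1/K)\ell(i,j)$. If $(i,j)$ and $(j,k)$ are cheap, so is $(i,k)$.

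Let $a$ be the largest index with $(0,a)$ cheap, and let $b\ge a$ be the smallest index with $(b,m)$ cheap. If $a=b$, the single edge $uv$ suffices. Otherwise,
$$\text{no }(a,k)\text{ with }k>a\text{ is cheap, and no }(k,b)\text{ with }a\le k<b\text{ is cheap.} \tag{2}$$
In particular $x_ax_{a+1}$ and $x_{b-1}x_b$ lie in $E$, so $x_a,\dots,x_b\in V(E)$.

Suppose a dead cluster $S$ contains $x_a$ but not $x_b$. Let $k>a$ be the first index with $x_k\notin S$. Each of $x_a,\dots,x_{k-1}$ spent its whole budget on subsets of $S$ that contain it. The subpath from $x_a$ to $x_k$ crosses all these subsets, so
$$\ell(a,k)\ge\phi(x_a)+\dots+\phi(x_{k-1}).$$
The right side is at least $K$ times the $\rho$-length of the $E$-edges on the subpath. Thus $(a,k)$ is cheap, contradicting (2). Symmetrically, no dead cluster contains $x_b$ but not $x_a$.

Hence $x_a$ and $x_b$ lie in one component of $T'$. Join $u$ to the portal of $x_a$, and $v$ to the portal of $x_b$. Since $(0,a)$ and $(b,m)$ are cheap, property 2 holds. ∎

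## 3. The algorithm

### 3.1 Bounding the range of lengths

For each integer $m$, handle the demands with length in $[n^m,n^{m+1})$ as a separate instance. Suppose the longest active demand lies in instance $m$. Instances $m$ and $m-1$ each have optimum at most OPT. All remaining demands have total length at most $n\cdot n^{m-1}\le\mathrm{OPT}$. The separation therefore loses a factor of at most three, and each update affects only one instance.

After scaling, we may assume that all demand lengths lie in $[n,n^2)$. The active set $D$ then satisfies $|D|\le\mathrm{OPT}$.

### 3.2 Stages, links and dirt

Fix an integer $s\ge1$, and put $\beta=2^s$ and $G=\lceil(1+2\log n)/s\rceil$. *Stage* $i\in\{1,\dots,G\}$ consists of the integer *levels* $j$ with $\beta^{i-1}\le2^j<\beta^i$.

Each stage stores a set $L_i$ of virtual edges, called *links*. To build stage $i$, record the active demands as a snapshot $D_i$. Then process its levels $j$ in increasing order, with $L$ denoting the links of all lower stages together with those added so far:

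> While there are points $x,y$ with $0<(d/L)(x,y)\le2^j$, each an endpoint of a demand of $D_i$ that $L$ does not connect, add the link $xy$ and give it weight $2^j$.

The links form a forest. They connect all of $D_G$, because the last level has $2^j\ge n^2$.

A *reset at $i$* discards stages $i,\dots,G$ and rebuilds them in order. Initially all stages are built with no demands. Let $u_i$ count the updates since stage $i$ was last built. Let $W$ be the total weight of the current links, and define the *dirt*
$$\Delta=\sum_i u_i\beta^i.$$

**Lemma 5.** There is an absolute constant $c_0\ge1$ such that, under any schedule of resets, $W\le c_0(\mathrm{OPT}+\Delta)$.

*Proof.* For $e\in D$, let $i(e)$ be the first stage whose snapshot contains $e$, or $G+1$ if there is none. All higher snapshots also contain $e$. If $i(e)>1$, the insertion of $e$ is counted by $u_{i(e)-1}$. In that case attach a new pendant edge of length $\beta^{i(e)-1}$ to each endpoint of $e$, and move the demand to the two new leaves. The modified demands have optimum at most $\mathrm{OPT}+2\Delta$.

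For a level $j$ in stage $i$, define $\rho^j$ by contracting the links of levels at most $j$ and the pendant edges of demands with $i(e)\le i$. Consider its open classes with respect to the modified demands. An uncontracted leaf is a singleton open class, at distance at least $\beta^i>2^j$ from every other point. Every other open class contains an endpoint of a demand of $D_i$ that is unconnected after level $j$. By the stopping condition, all $k_j$ open classes are more than $2^j$ apart. Lemma 3 gives
$$\sum_jk_j2^j=O(\mathrm{OPT}+\Delta).$$

Now take a level $j\ge1$, in stage $i$. The number of links it adds is at most the number of link components that, at its start, contain an endpoint of an unconnected demand of $D_i$. Demands deleted since the snapshot account for at most $2u_i$ of these components. Each other component gives a distinct open class of $\rho^{j-1}$: either its own class or an uncontracted leaf attached to it. So the level adds at most $k_{j-1}+2u_i$ links.

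Level 0 adds at most $2|D_1|\le2\,\mathrm{OPT}+2u_1$ links. Summing the weights gives $W\le2\,\mathrm{OPT}+2\sum_jk_j2^j+2\Delta$. ∎

### 3.3 Turning links into real edges

A link may be much longer in $d$ than its weight, so we cannot simply buy it. Instead we apply Lemma 4 along a prefix decomposition of the stages, as in the logarithmic method [BS80].

Fix the constant base $B=2^{\lceil2/\varepsilon\rceil}$, and let $K$ be the number of base-$B$ digits of $G$. Let $p(i)$ be $i$ with its lowest nonzero digit set to zero. Iterating $p$ reaches 0 in at most $K$ steps.

The *block* of $i$ consists of stages $p(i)+1,\dots,i$. Let $W_i$ be the total weight of the links in this block. If the block of $i$ contains stage $t$ and the lowest nonzero digit of $i$ has place value $B^m$, then $i$ is a multiple of $B^m$ in $[t,t+B^{m+1})$. Each stage therefore lies in at most $BK$ blocks, and
$$\sum_iW_i\le BKW. \tag{3}$$

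Put $\rho_i=d/(L_1\cup\dots\cup L_i)$, $\rho_0=d$ and $\eta_i=\beta^{i-1}$. For each link in the block of $i$, take the shortest path that justified its creation. Let $E_i$ consist of all edges of these paths other than the block's own links. Then $\rho_{p(i)}(E_i)\le W_i$. By induction on the order of creation, $E_i$ connects the endpoints of every link in the block. Hence $\rho_{p(i)}/E_i\le\rho_i$.

Apply Lemma 4 to $(\rho_{p(i)},E_i,K,\eta_i)$, obtaining a forest $H_i$. Define the *expansion* of a pair $e$ recursively. Set $\mathrm{Ex}_0(e)=\{e\}$. For $i\ge1$, take the at most two edges that Lemma 4 adds to $H_i$ to connect $e$, and let $\mathrm{Ex}_i(e)$ be the union of their expansions under $\mathrm{Ex}_{p(i)}$. The real edges of stage $i$ are
$$F_i=\bigcup_{e\in L_i}\mathrm{Ex}_i(e)\ \cup\ \bigcup_{e\in H_i}\mathrm{Ex}_{p(i)}(e).$$
They depend only on stages $1,\dots,i$, and we compute them when stage $i$ is built.

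**Lemma 6.** The set $\bigcup_iF_i$ connects the endpoints of every link. Moreover,
$$\sum_id(F_i)=O(K^2W),\qquad \sum_i|F_i|\,\eta_i\le11BK^22^KW.$$

*Proof.* By induction on $i$, the set $F_1\cup\dots\cup F_i$ connects the endpoints of every edge of $H_i$, and together with $\mathrm{Ex}_i(e)$ it connects any pair $e$. This proves the first assertion.

After $m$ steps of expanding $e$ from stage $i$, there are at most $2^m$ edges. In particular $|\mathrm{Ex}_i(e)|\le2^K$. The next step multiplies their total length by at most $1+1/K$ and adds at most $2^{m+1}\eta_{p^m(i)}$. The $m$ erased digits occupy distinct positions, so $p^m(i)\le i-(2^m-1)$. Therefore
$$d(\mathrm{Ex}_i(e))\le\Big(1+\frac1K\Big)^K\Big(\rho_i(e)+\eta_i\sum_{m\ge0}2^{m+2-2^m}\Big)\le3\rho_i(e)+18\eta_i.$$

Every $e\in L_i$ has $\rho_i(e)=0$, and $|L_i|\le W_i/\eta_i$. Lemma 4 gives $\rho_{p(i)}(H_i)\le10KW_i$ and $|H_i|\le10KW_i/\eta_i$. Thus $d(F_i)=O(KW_i)$ and $|F_i|\eta_i\le11K2^KW_i$. Now apply (3). ∎

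### 3.4 Critical resets and the proof of Theorem 2

Put $\Lambda=44c_0\beta BK^22^K$. Call stage $i$ *critical* if
$$\Lambda u_i>\sum_{t\ge i}|F_t|.$$
After each update, the algorithm does the following:

1. Increment every $u_i$.
2. While some stage is critical, reset at a critical stage.
3. Output $\bigcup_iF_i$, together with a direct edge for each active demand outside $D_G$.

Each reset zeroes a positive counter, so step 2 performs at most $G$ resets. Each reset takes polynomial time. The output is feasible by Lemma 6.

**Cost.** When no stage is critical, Lemma 6 gives
$$\Delta\le\frac1\Lambda\sum_t|F_t|\sum_{i\le t}\beta^i\le\frac{2\beta}{\Lambda}\sum_t|F_t|\eta_t\le\frac{W}{2c_0}.$$
Lemma 5 then gives $W\le2c_0\mathrm{OPT}$, and so $\Delta\le\mathrm{OPT}$. The direct edges cost at most $u_Gn^2\le\Delta$. The ratio is thus $O(K^2)$.

**Recourse.** Each update increases $\sum_iu_i$ by $G$. A reset at $i$ decreases this sum by at least $u_i$ and discards fewer than $\Lambda u_i$ real edges. So the first $T$ updates discard at most $\Lambda GT$ edges from the sets $F_i$.

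Every edge ever created in these sets has been discarded or is still present. Since $L_i$ and $H_i$ are forests on at most $2T$ points, at most $4T2^KG$ edges are present. Each direct edge is added once and removed at most once. As $2^K\le2G^{\varepsilon/2}$, the recourse is
$$O(\Lambda G)=O(\beta G^{1+\varepsilon}).$$

If $R\le\log^4n$, take $s=1$. Otherwise take $s=\lceil\frac12\log R\rceil$. In both cases the recourse is $O(R)$ and $K=O(\lambda)$. This proves Theorem 2. ∎

**Remark.** The output can be made a forest on the active terminals alone. Maintain a spanning forest of the output and an Euler tour of each tree, with one marked occurrence per vertex. Each edge change splices the tours in $O(1)$ places. For each tour, output the path through its active terminals in order. This at most doubles the cost and multiplies the recourse by a constant.

## 4. A covering game

Let $M$ be a positive multiple of $2^{12}$. In the game of *height* $h$, the *level-$g$ cells*, for $0\le g\le h$, are the $M^{h-g}$ equal subintervals of $[0,1]$. Thus each cell of positive level has $M$ children. For subsets of $[0,1]$, we write $|\cdot|$ for measure and ignore endpoints.

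Initially $Y_0=\emptyset$. In round $g=1,\dots,h$:

1. The adversary *requests* some level-$g$ cells, with union $A_g$.
2. The player chooses a union $Y_g\supseteq A_g$ of level-$g$ cells and pays $|Y_g\triangle Y_{g-1}|$.

We compare the player's total cost with $|A|$, where $A=\bigcup_gA_g$.

A game of height $h$ can be played inside a cell $V$ of level $t+h$ during rounds $t+1,\dots,t+h$ of a larger game. All measures then scale by $|V|$. Starting from $Y_t$ instead of $\emptyset$ saves the player at most $|Y_t\cap V|$.

### 4.1 An oblivious adversary

**Lemma 7.** For each $j\ge0$ there is a distribution on request sequences of height $2^{j+1}-1$ with $\mathbb E|A|\le4/(j+4)$, against which every player has expected cost at least 1.

*Proof.* For $j=0$, request $[0,1]$. Given the distribution for $j$, of height $h$, construct one of height $2h+1$ as follows. Let $Z$ be the union of the left halves of the level-$(h+1)$ cells.

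- In rounds $1,\dots,h$, play the old distribution inside each level-$h$ cell of $Z$.
- In round $h+1$, request nothing.
- With probability $1/2$, play an independent copy of the old distribution on $[0,1]$ in the last $h$ rounds. Otherwise request nothing more.

Put $y=\mathbb E|Y_{h+1}|$. Through round $h+1$, the expected cost is at least $1/2$ inside $Z$ and at least $y/2$ outside $Z$. The remaining rounds cost at least $(1-y)/2$ in expectation. The total is at least 1.

By independence, $a_j=\mathbb E|A|$ satisfies $a_{j+1}=1-(1-a_j/2)^2=a_j-a_j^2/4$. Hence $1/a_{j+1}\ge1/a_j+1/4$, and $a_0=1$. ∎

### 4.2 An adaptive adversary

Fix the constants
$$\gamma=2^{-10},\qquad\tau=2^{-5},\qquad\delta=\tau^2/4=2^{-12},\qquad k=16/\delta=2^{16}.$$
For $r\ge1/2$, put $\alpha=(2r)^{-1/2}$. An *$r$-adversary* is a randomized adaptive strategy that guarantees the following against every deterministic player:

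- **(a)** $\mathbb E[\text{cost}-r|A|]\ge\gamma$.
- **(b)** $|A|\le\alpha$ always.
- **(c)** $\mathbb E|v\cap(A_1\cup\dots\cup A_g)|\le2\alpha|v|$ for every $g$ and every level-$g$ cell $v$.

Requesting $[0,1]$ is a $\frac12$-adversary of height 1.

**Lemma 8.** An $r$-adversary of height $h$ yields an $r'$-adversary of height $k(h+1)$, where $r'=r+\gamma\sqrt{2r}$.

*Proof.* Put $\alpha'=(2r')^{-1/2}$. Since $r\le r'\le2r$, we have $\alpha'\le\alpha\le2\alpha'$ and $r\alpha'^2\ge1/4$.

**The strategy.** Let $g_i=i(h+1)$. Phase $i\in\{1,\dots,k\}$ consists of rounds $g_{i-1}+1,\dots,g_i$. Write $X_i$ for the union of its requests, and put $U_i=X_1\cup\dots\cup X_i$. At the start of phase $i$, define for each level-$g_i$ cell $P$
$$y=\frac{|P\cap Y_{g_{i-1}}|}{|P|},\qquad p=\frac{|P\cap U_{i-1}|}{|P|}.$$
Call $P$ *played* if $y\le\gamma/2$ and $p\le\alpha'/2$. In each played cell, choose $\delta M$ children uniformly at random. Run independent copies of the $r$-adversary in these children during the first $h$ rounds of the phase. Make no other requests.

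Conditioned on the past, the choice of children and the coins of the other copies, each copy faces a deterministic player. So (a)–(c) apply to each copy.

**Properties (b) and (c).** By induction, $U_i$ has density at most $\alpha'$ in every level-$g_i$ cell. Indeed, an unplayed cell gains nothing, and a played cell ends with density at most $\alpha'/2+\delta\alpha\le\alpha'$. This proves (b), and (c) for the root.

Now let $v$ have level $g$ with $g_{i-1}\le g<g_i$. Earlier phases contribute at most $\alpha'|v|$ to the quantity in (c). Phase $i$ contributes at most $\delta\cdot2\alpha|v|\le\alpha'|v|$ in expectation. This proves (c).

**Property (a).** Define
$$\omega=\sum_i\mathbb E|X_i\cap U_{i-1}|,\qquad s_i=\mathbb E[\text{cost of phase }i-r|X_i|].$$
Then $\sum_i\mathbb E|X_i|=\mathbb E|A|+\omega$, so
$$\Sigma:=\mathbb E[\text{cost}-r|A|]=r\omega+\sum_is_i.$$
Since $(r'-r)|A|\le\gamma\alpha'/\alpha\le\gamma$, it suffices to prove $\Sigma\ge2\gamma$. Suppose instead that $\Sigma<2\gamma$. We first show that $A$ is large, and then that this forces a large overlap $\omega$.

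*Step 1: $\mathbb E|A|\ge\alpha'/4$.* Condition on the history before phase $i$ and fix a level-$g_i$ cell $P$. Let $z$ be the probability that $P\subseteq Y_{g_i}$. Consider the contribution of $P$ to $s_i$, per unit length.

- If $P$ is played, its chosen children contribute at least $\delta(\gamma-y)\ge\delta\gamma/2$, by (a). Its other children contribute at least $z(1-\delta-y)\ge z/2$.
- If $P$ is not played, it contributes at least $z(1-y)+(1-z)y$. This is at least $z-y$ and at least $\min(y,1-y)$.

In both cases the contribution is nonnegative and at least $(z-y)/2$. So $s_i\ge0$, and telescoping gives $\mathbb E|Y_{g_i}|\le2\sum_ts_t\le4\gamma$ for every $i$.

Call $P$ *good* if $y\le1/2$ and $p\le\alpha'/2$. A good cell contributes at least $\delta\gamma/2$ per unit length, whether or not it is played. Some phase has $s_i\le2\gamma/k=\delta\gamma/8$. In that phase the good cells have expected total measure at most $1/4$. The cells with $y>1/2$ have expected total measure at most $8\gamma\le1/4$. Hence the cells with $p>\alpha'/2$ have expected total measure at least $1/2$, which proves Step 1.

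*Step 2: $\omega\ge\alpha'^2/96$.* Let $f_i(x)$ be the density of $U_i$ in the level-$g_i$ cell containing $x$. Thus $f_0=0$ and $f_k=|A|$. Again condition on the history before phase $i$ and fix $P$. Put
$$\nu=\frac1{|P|}\int_P(f_{i-1}-p)^2,\qquad q=\frac{|X_i\cap P|}{|P|},\qquad w=\frac{\mathbb E|X_i\cap U_{i-1}\cap P|}{|P|}.$$

Suppose $P$ is played. Call a cell in $P$ of level at least $g_{i-1}$ *thin* if $U_{i-1}$ has density less than $p-\tau\alpha'$ in it. The maximal thin cells are disjoint and are determined by the history. Each lies within a child of $P$, since $P$ is not thin. By Jensen's inequality, their total measure is at most $\nu|P|/(\tau\alpha')^2$.

Let $q'|P|$ be the measure of the union of the phase-$i$ requests that are contained in thin cells. Applying (c) to each maximal thin cell gives
$$\mathbb Eq'\le\delta\cdot2\alpha\cdot\frac{\nu}{(\tau\alpha')^2}\le\frac{\nu}{\alpha'}.$$
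The remaining maximal requested cells of this phase are disjoint and not thin, and have total measure at least $(q-q')|P|$. Using $p\le\alpha'/2$, we get
$$w\ge(p-\tau\alpha')\,\mathbb E[q-q']\ge(p-\tau\alpha')\,\mathbb Eq-\nu/2.$$
On $P$ we have $f_i\le p+q$. Also $q\le\delta\alpha\le2\delta\alpha'$ and $2\tau+2\delta\le1/8$. Hence, on $P$,
$$\mathbb Ef_i^2\le p^2+2p\,\mathbb Eq+\mathbb Eq^2\le(p^2+\nu)+2w+\frac{\alpha'}8\,\mathbb Eq.$$
This bound also holds if $P$ is not played, since then $q=0$.

The term $p^2+\nu$ is the mean of $f_{i-1}^2$ over $P$. Integrating, taking expectations and summing over the phases therefore gives
$$(\mathbb E|A|)^2\le\mathbb E\big[|A|^2\big]\le2\omega+\frac{\alpha'}8\big(\mathbb E|A|+\omega\big).$$
By Step 1, $3\omega\ge\mathbb E|A|\,(\mathbb E|A|-\alpha'/8)\ge\alpha'^2/32$. This proves Step 2.

It follows that $\Sigma\ge r\omega\ge1/384>2\gamma$, a contradiction. ∎

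Each application of Lemma 8 increases $\sqrt r$ by at least $\gamma/2$ and multiplies the height by at most $2^{17}$.

**Corollary 9.** For each $j\ge0$ there is an $r$-adversary of height at most $2^{17j}$ with $r\ge(\gamma j/2)^2$.

## 5. From the game to Steiner forest

A cell $[a,b]$ will represent the demand $\{a,b\}$. Later rounds have far fewer cells than earlier ones, so they should not give an algorithm enough recourse to revise its earlier choices. An amortized algorithm could, however, save recourse for later. We use temporary demands to exhaust such savings. This is where deletions are needed.

**Lemma 10.** Suppose an algorithm on the line is $C$-competitive with recourse $R$ on sequences with at most $n$ insertions. Let $M\ge2(R+h)$ and $M^h\le n$. Then there is a player for the game of height $h$ whose expected cost on every fixed request sequence is at most
$$2C|A|+\xi,\qquad\text{where}\quad\xi=\frac{h\,\big(12(R+h)^2+8C\big)}{\sqrt M}.$$
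If the algorithm is deterministic, so is the player.

*Proof.* Put $N_g=M^{h-g}$, $\ell_g=1/N_g$, $R_g=R+g$ and $Q=2(R+h)^2$. Let $\mathrm{rec}(\pi)$ be the algorithm's expected total number of edge changes on the update sequence $\pi$.

**Exhausting saved recourse.** A *loop at $\pi$* is a possibly empty update sequence $\sigma$ that inserts some cell demands and deletes exactly those demands, in any valid order, such that $\pi\sigma$ has at most $n$ insertions. There are finitely many loops at $\pi$.

We construct update sequences $\pi_g$, determined by $A_1,\dots,A_g$, after which exactly the cells requested so far are active. They will satisfy
$$\mathrm{rec}(\pi_g\sigma)-\mathrm{rec}(\pi_g)\le R_g|\sigma|\quad\text{for every loop }\sigma\text{ at }\pi_g. \tag{4}$$
The empty sequence $\pi_0$ satisfies (4) by the recourse guarantee.

In round $g$, let $\iota$ insert the requested cells. Choose a loop $\sigma$ at $\pi_{g-1}\iota$ that maximizes $\mathrm{rec}(\pi_{g-1}\iota\sigma)-R_g|\sigma|$, and put $\pi_g=\pi_{g-1}\iota\sigma$. A loop followed by another loop is a loop, so maximality gives (4).

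Following $\iota\sigma$ by the deletion of the demands of $\iota$ gives a loop at $\pi_{g-1}$. Comparing $\sigma$ with the empty loop, and then applying (4) for $g-1$, we obtain
$$R_g|\sigma|\le\mathrm{rec}(\pi_g)-\mathrm{rec}(\pi_{g-1})\le R_{g-1}(|\sigma|+2N_g).$$
Thus $|\sigma|\le2R_{g-1}N_g$, and
$$\mathrm{rec}(\pi_g)-\mathrm{rec}(\pi_{g-1})\le QN_g. \tag{5}$$
Round $g$ makes at most $R_gN_g$ insertions, and $\sum_{g\ge1}R_gN_g\le2(R+h)M^{h-1}\le n$. Inductively, there is always room for the insertions $\iota$.

**The player.** Let $F_g$ be the algorithm's output after $\pi_g$, with $F_0=\emptyset$. The optimum at that point is at most $|A|\le1$: join consecutive terminals within each component of $A$. By (5), $t_g=|F_g\triangle F_{g-1}|$ satisfies $\ell_{g-1}\mathbb Et_g\le Q/M$.

Let $F_g'$ consist of the edges of $F_g$ of length at most $\sqrt M\,\ell_g$. Call the other edges of $F_g$ *long*, and let $b_g$ be their number. Competitiveness gives $\ell_g\mathbb Eb_g\le C/\sqrt M$.

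Call a level-$g$ cell $[a,b]$ *spanned* if some path in $F_g'$ joins a point $\le a$ to a point $\ge b$. Let $S_g$ be the union of the spanned level-$g$ cells. The player chooses $Y_g=S_g\cup A_g$.

**Few requested cells are unspanned.** If a cell $[a,b]$ requested in round $g$ is not spanned, then the $F_g'$-component of $a$ contains an endpoint of a long edge. Two such cells have their left endpoints in different components, since otherwise the left cell would be spanned. Therefore
$$|A_g\setminus S_g|\le2b_g\ell_g. \tag{6}$$

**Newly spanned cells require new length.** Let $J=F_g'\setminus F_{g-1}'$, so that $|J|\le t_g+b_{g-1}$. Consider a level-$(g-1)$ cell $v\subseteq S_g\setminus S_{g-1}$ whose interior contains no endpoint of an edge of $J$.

Take a path in $F_g'$ across $v$, and split it into edges of $J$ and subpaths of $F_{g-1}'$. No breakpoint lies in the interior of $v$, so one piece crosses all of $v$. Since $v$ was not spanned in round $g-1$, that piece is an edge of $J$. Hence
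$$|S_g\setminus S_{g-1}|\le d(J)+2(t_g+b_{g-1})\ell_{g-1}. \tag{7}$$
Every edge of $F_{g-1}'\setminus F_g'$ is absent from $F_g$, so
$$d(J)\le d(F_g')-d(F_{g-1}')+t_g\sqrt M\,\ell_{g-1}. \tag{8}$$

Combining (6)–(8) gives
$$\mathbb E|Y_g\setminus Y_{g-1}|\le\mathbb E\big[d(F_g')-d(F_{g-1}')\big]+\frac{3Q+4C}{\sqrt M}.$$
The sum over $g$ is at most $C|A|+h(3Q+4C)/\sqrt M$. Since $Y_0=\emptyset$, the player's cost is at most $2\sum_g|Y_g\setminus Y_{g-1}|$. ∎

**Proof of Theorem 1.** Let $C$ be the competitive ratio. Since $C\ge1$, we may assume that $\lambda$ exceeds a large constant. Let $j$ be the largest integer for which $\bar h=2^{17j}$ satisfies $\bar h^2\le c\log n/\log R$, where $c>0$ is a small absolute constant. Then $j=\Omega(\lambda)$. If $C>\bar h^2$ we are done, so assume $C\le\bar h^2$.

Let $M$ be the least multiple of $2^{12}$ with $\sqrt M>20\bar h(R+\bar h)^2/\gamma$. Then $\log M=O(\bar h\log R)$, so $M^{\bar h}\le n$ if $c$ is small enough. Lemma 10 therefore applies to every height $h\le\bar h$, with $\xi<\gamma$.

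If the algorithm is randomized, Lemma 7 gives $1\le8C/(j+4)+\gamma$. Thus $C=\Omega(\lambda)$.

If the algorithm is deterministic, the bound of Lemma 10 holds for every request sequence, including those chosen adaptively. Corollary 9 gives
$$r\,\mathbb E|A|+\gamma\le2C\,\mathbb E|A|+\xi.$$
Since $\xi<\gamma$, we get $2C>r\ge(\gamma j/2)^2$. Thus $C=\Omega(\lambda^2)$. ∎

## 6. What remains open

For randomized algorithms with polylogarithmic recourse, our bounds leave a gap between $\Omega(\log\log n)$ and $O((\log\log n)^2)$. Theorem 2 is amortized and does not cover recourse $O(\log n)$ or less. We do not resolve whether insertions alone allow both constant ratio and constant recourse [LMST26, Question 5.1].

## References

- [AAGPS19] A. Abboud, R. Addanki, F. Grandoni, D. Panigrahi, B. Saha. Dynamic set cover: improved algorithms and lower bounds. STOC 2019.
- [BC97] P. Berman, C. Coulston. On-line algorithms for Steiner tree problems. STOC 1997.
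- [BHM11] M. Bateni, M. Hajiaghayi, D. Marx. Approximation schemes for Steiner forest on planar graphs and graphs of bounded treewidth. J. ACM, 2011.
- [BS80] J. Bentley, J. Saxe. Decomposable searching problems I: static-to-dynamic transformation. J. Algorithms, 1980.
- [GK14] A. Gupta, A. Kumar. Online Steiner tree with deletions. SODA 2014. arXiv:1312.7296.
- [GK15] A. Gupta, A. Kumar. Greedy algorithms for Steiner forest. STOC 2015.
- [GW95] M. Goemans, D. Williamson. A general approximation technique for constrained forest problems. SIAM J. Comput., 1995.
- [IW91] M. Imase, B. Waxman. Dynamic Steiner tree problem. SIAM J. Discrete Math., 1991.
- [LMST26] Y. Long, S. Mahabadi, S. Sarkar, J. Tarnawski. Online Steiner forest with recourse. ICALP 2026. arXiv:2605.09821.
- [SU23] S. Solomon, A. Uzrad. Dynamic $((1+\epsilon)\ln n)$-approximation algorithms for minimum set cover and dominating set. STOC 2023. arXiv:2312.17625.
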